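\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\title{Anderson localization for lattice gauge fields with finite or continuous structure group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the covariant Laplacian of a random connection on $\Z^d$, $d\geq2$, exhibits Anderson localization near the edges of its spectrum. The structure group may be finite and the connection may be correlated. The result covers independent random signs, and every Gibbs state of lattice gauge theory with group $\Z_k$, $\mathrm U(N)$ or $\mathrm{SU}(N)$, at every coupling.
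\end{abstract}

\section{Introduction}

Schr\"odinger operators acting on sections of vector bundles over infinite graphs were given a general framework by G\"uneysu, Milatovic and Truc \cite{GMT}. They proved a Feynman--Kac formula and deduced that the corresponding semigroups are dominated by scalar ones. Domination discards the parallel transport. It therefore gives bounds valid for all connections, but it cannot tell what a connection does to the spectrum. A basic question of the latter kind is whether disorder in the connection alone turns part of the absolutely continuous spectrum of the Laplacian on $\Z^d$ into point spectrum.

The natural random connections are those of lattice gauge theory, for which localized low modes have been observed numerically \cite{Ba,Gr}. The rigorous results known to us concern the group $\mathrm U(1)$ and $d=2$. Nakamura \cite{Na} established Lifshitz tails. Klopp, Nakamura, Nakano and Nomura \cite{KNNN} proved localization near the spectral edges when the fluxes cancel on the dominoes of a fixed tiling. Erd\H os and Hasler \cite{EH} removed this constraint, for independent fluxes with a $C^2$ density supported away from $0$ and $\pi$. These proofs of localization differentiate eigenvalues with respect to the fluxes.

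For a finite structure group there is nothing to differentiate. The simplest example is the adjacency operator of $\Z^d$ with independent signs on the edges. The corresponding problem for Bernoulli \emph{potentials} was solved by Bourgain and Kenig \cite{BK} in the continuum, by Ding and Smart \cite{DS} on $\Z^2$ and by Li and Zhang \cite{LZ} on $\Z^3$, using quantitative unique continuation. Imbrie \cite{Im} treated discrete potentials with many values at weak hopping. These arguments use that raising a potential raises the eigenvalues. Changing a sign is an indefinite perturbation, and it can even be a gauge transformation on the support of an eigenfunction. We know of no earlier localization theorem in dimension $d\geq 2$ for random signs, or for a non-abelian gauge field.

\emph{Our main result, Theorem \ref{main}, establishes localization near the bottom of the spectrum in all these cases and in every dimension $d\geq2$.} It concerns the operator
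\[
H_{\Phi,V}f(x)=\sum_{y\sim x}\big(f(x)-\Phi_{y,x}f(y)\big)+V(x)f(x),
\]
where $V\geq0$ is a fixed bounded potential, for instance $V=0$. The only assumption on the law of $\Phi$ is that the conditional law of each edge, given the others, dominates a fixed multiple of Haar measure. No independence, mixing or stationarity is needed. As applications we treat lattice gauge theories (Corollary \ref{gauge}), and random signs and random coverings (Corollary \ref{signs}).

The proof is a multiscale analysis in the tradition of \cite{FS,DK}, with two ingredients in place of the usual Wegner estimate. The first is an integer attached to each sphere, the dimension of the space of solutions that decay outwards there. It can increase only at rare bad cubes. The second is a variational lemma on a frustrated block of side three, which shows that changing the connection on such a block can lower this integer. We also use several known ideas. The propagation of lower bounds through the eigenvalue equation goes back at least to \cite{CS}. Removing resonances one after another with the help of such bounds appears in \cite{Im}. The initial estimate is a Lifshitz argument as in \cite{Na}, and the passage from one energy to an interval follows the pattern of \cite{ETV,GK}.

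The paper is organized as follows. Sections \ref{setting}--\ref{operators} introduce the lattice, the structure groups and the operators. The main theorem is stated in Section \ref{random} and applied in Section \ref{applications}. Section \ref{proof} contains its proof. In the appendix we verify our hypothesis on the structure group in the standard examples.

\section{Main results}

\subsection{Setting}\label{setting}

We fix $d\geq2$ and consider the graph $\Z^d$ with unit weights, writing $x\sim y$ for nearest neighbors. For $x\in\Z^d$ we put $|x|:=\max_i|x_i|$ and
\[
\Lambda_r(x):=\{y\in\Z^d:|y-x|\leq r\},\qquad \Lambda_r:=\Lambda_r(0).
\]
The set of edges with both ends in $\Lambda\subset\Z^d$ is denoted by $\cE(\Lambda)$, and $\|f\|_\Lambda$ is the $\ell^2$-norm of $f$ on $\Lambda$.

\subsection{Structure groups and connections}

Let $G$ be a closed subgroup of $\mathrm O(n)$, $n\geq1$, with normalized Haar measure $\dd g$. A \emph{connection} $\Phi$ assigns to all $x\sim y$ an element $\Phi_{x,y}\in G$ with $\Phi_{y,x}=\Phi_{x,y}^{-1}$. We need $G$ to allow frustration in the following sense.

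\begin{Definition}\label{adm}
(i) A function $f:\Lambda_1\to\R^n$ is \emph{locked} to a connection $\Phi$ on $\Lambda_1$ if, for all $x\sim y$ in $\Lambda_1$, the vector $\Phi_{y,x}f(y)$ is the unique point of the orbit $Gf(y)$ closest to $f(x)$.

(ii) The group $G$ is \emph{admissible} if there is a connection $\Phi^*$ on $\Lambda_1$ to which no nonzero function is locked.
\end{Definition}

For $G=\{\pm1\}$, a nonzero $f$ is locked if and only if $\Phi_{y,x}f(x)f(y)>0$ on every edge. This is impossible if the signs around some plaquette have product $-1$. The following is proved in the appendix.

\begin{Proposition}\label{groups}
The following groups are admissible\emph{:}
\begin{enumerate}
\item[\emph{(i)}] every $G$ acting transitively on the unit sphere, in particular $\{\pm1\}=\mathrm O(1)$, $\mathrm U(N)$, $\mathrm{Sp}(N)$, and $\mathrm{SO}(N)$, $\mathrm{SU}(N)$ for $N\geq2$\emph{;}
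\item[\emph{(ii)}] the symmetric group $S_k$, $k\geq2$, acting on the vectors in $\R^k$ with sum zero\emph{;}
\item[\emph{(iii)}] every compact connected semisimple Lie group in its adjoint representation\emph{;}
\item[\emph{(iv)}] the cyclic groups $\Z_k\subset\mathrm U(1)$, $k\geq3$.
\end{enumerate}
\end{Proposition}

\subsection{Operators under consideration}\label{operators}

A \emph{potential} assigns to each $x$ a real symmetric $n\times n$ matrix $V(x)$. We assume $0\leq V(x)\leq v$ for all $x$, and put $\sigma:=4d+v$. The operator $H=H_{\Phi,V}$ acts in $\ell^2(\Z^d;\C^n)$. It has the form
\[
\langle f,Hf\rangle=\sum_{\{x,y\}\in\cE(\Z^d)}|f(x)-\Phi_{y,x}f(y)|^2+\sum_x\langle f(x),V(x)f(x)\rangle ,
\]
so that $0\leq H\leq\sigma$. Its compression to $\Lambda$ is denoted by $H_\Lambda$. For a bounded operator $T$ we write $T(x,y)$ for its $n\times n$ matrix elements and $|T(x,y)|$ for their operator norms.

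\begin{Remark}
A group $G\subset\mathrm U(N)$ is regarded as a subgroup of $\mathrm O(2N)$. After a constant change of basis, $H$ is then the direct sum of the usual operator on $\ell^2(\Z^d;\C^N)$ and its complex conjugate. All results below therefore apply to the usual operator.
\end{Remark}

\subsection{Random connections and the localization theorem}\label{random}

\begin{Definition}
Let $\varepsilon>0$. A probability measure $\PP$ on the set of connections is \emph{$\varepsilon$-nondegenerate} if, for every edge $e$, the conditional law of $\Phi_e$ given all other edges is almost surely at least $\varepsilon\,\dd g$.
\end{Definition}

Let $\cE$ be a finite set of edges, and let $\Phi^g$ be obtained from $\Phi$ by putting $g\in G^{\cE}$ on $\cE$. Applying the definition to one edge after another gives
\begin{equation}\label{resample}
\EE\int_{G^{\cE}}u(\Phi^g)\,\dd g\leq\varepsilon^{-|\cE|}\,\EE\, u(\Phi)\qquad\text{for all Borel }u\geq0 .
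\end{equation}
The same holds conditionally on any set of edges disjoint from $\cE$. Moreover, the conditional law on $\cE$ given all other edges, completed by independent Haar variables outside $\cE$, is almost surely again $\varepsilon$-nondegenerate.

\begin{Theorem}\label{main}
Let $G$ be admissible. There are $\gamma,\mu',\zeta',C>0$, depending only on $d,G,\varepsilon,v$, such that the following assertions hold for every $\varepsilon$-nondegenerate $\PP$ and every potential with $0\leq V\leq v$.
\begin{enumerate}
\item[\emph{(i)}] Almost surely, the range of $1_{[0,\gamma)}(H)$ has an orthonormal basis of eigenfunctions of $H$, each of which is $O(\e^{-\mu'|x|})$.
\item[\emph{(ii)}] For all $x,y$, with the supremum taken over Borel functions,
\[
\EE\sup_{|u|\leq1}\big|(u1_{[0,\gamma)})(H)(x,y)\big|\leq C\e^{-|x-y|^{\zeta'}} .
\]
\item[\emph{(iii)}] For all $x$, all $\lambda\in[0,\gamma]$ and all $0<\eta<1$,
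\[
\EE\,\big|1_{[\lambda-\eta,\lambda+\eta]}(H)(x,x)\big|\leq C\exp\big(-(\log\eta^{-1})^{\zeta'}\big).
\]
\end{enumerate}
\end{Theorem}

The proof is given in Section \ref{proof}. For $V=0$ the interval $[0,\gamma)$ always lies in the spectrum:

\begin{Corollary}\label{free}
Let $V=0$ in Theorem \ref{main}. Almost surely $\mathrm{spec}(H)=[0,4d]$, and $H$ has dense pure point spectrum with exponentially decaying eigenfunctions in $[0,\gamma)\cup(4d-\gamma,4d]$.
\end{Corollary}

\begin{proof}
Apply (\ref{resample}) in infinitely many disjoint cubes. Almost surely there is, for every $k$, a cube of radius $k$ on which all $\Phi_{x,y}$ are within $1/k$ of the identity. Plane waves cut off to these cubes are Weyl sequences for all points of $[0,4d]$. Finally, multiplication by $(-1)^{x_1+\dots+x_d}$ transforms $H$ into $4d-H$.
\end{proof}

\begin{Remark}
1. Taking $u(s)=\e^{-\mathrm its}$ in (ii) gives strong dynamical localization. Part (iii) is a modulus of continuity for the density of states, which is better than every power of $1/\log\eta^{-1}$.

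2. We make no claim about energies away from the edges, and we do not know whether admissibility can be weakened to the absence of $G$-invariant vectors. The results of \cite{KNNN,EH} are not contained in ours, since they concern flux distributions that avoid $0$.
\end{Remark}

\subsection{Applications}\label{applications}

\subsubsection{Lattice gauge theories}

Let $\widehat G$ be a compact group, $S$ a continuous real class function on $\widehat G$ with $S(g^{-1})=S(g)$, and $\beta\in\R$. Lattice gauge theory is given by the formal density $\exp(\beta\sum_PS(U_P))$ with respect to Haar measure, where $U_P$ is the holonomy of $U$ around the plaquette $P$. Wilson's action is $S=\mathrm{Re}\,\mathrm{tr}$.

\begin{Corollary}\label{gauge}
Let $\pi$ be a representation of $\widehat G$ with admissible image. For every $d\geq2$, every $\beta$ and every infinite volume Gibbs state, Theorem \ref{main} and Corollary \ref{free} hold for $\Phi=\pi(U)$.
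\end{Corollary}

\begin{proof}
An edge belongs to $2(d-1)$ plaquettes, so its conditional density is at least $\exp(-4(d-1)|\beta|\,\|S\|_\infty)$. The representation maps Haar measure to Haar measure.
\end{proof}

\subsubsection{Random signs and random coverings}

\begin{Corollary}\label{signs}
\emph{(i)} Give the edges of $\Z^d$ independent signs, each equal to $-1$ with a fixed probability in $(0,1)$. Almost surely the signed adjacency operator has spectrum $[-2d,2d]$, and near $\pm2d$ this spectrum is pure point with exponentially decaying eigenfunctions.

\emph{(ii)} Consider the $k$-fold covering graph of $\Z^d$, $k\geq2$, defined by independent uniform permutations on the edges. Almost surely its Laplacian is the direct sum of the Laplacian of $\Z^d$ and an operator with dense pure point spectrum near $0$ and $4d$.
\end{Corollary}

\begin{proof}
For (i) take $G=\{\pm1\}$. For (ii) split $\R^k$ into the constant vectors and those with sum zero, and use Proposition \ref{groups} (ii).
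\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

The letters $c,C$ denote positive constants depending only on $d,G,\varepsilon,v$. We put
\[
\kappa_0:=4\dim G\cdot|\cE(\Lambda_1)|,\quad \kappa:=\kappa_0+3d+1,\quad p:=2d+\kappa+9,\quad\zeta:=p^{-2}.
\]
An integer $\ell_0$ will be taken sufficiently large in terms of $d,G,\varepsilon,v$; until Section \ref{end} the constants $c,C$ do not depend on it. We define
\[
\ell_{j+1}:=\ell_j^{\,p},\quad R:=\ell_0^2,\quad\gamma:=\ell_0^{-1/2},\quad \mu_0:=\frac{\gamma}{2\sigma},\quad\mu_{j+1}:=\mu_j-\frac1{\ell_j},\quad\mu:=\frac{\mu_0}2 .
\]
Then $\mu\leq\mu_j\leq1$ for all $j$. Until Section \ref{end} we fix $\lambda\in[0,\gamma]$. All functions are $\R^n$-valued, and $f$ \emph{solves in} $\Omega$ if $(H-\lambda)f=0$ on $\Omega$.

\subsection{Deterministic facts on solutions}

Let $\cS_r$ be the space of functions on $\Lambda_{r+1}$ that solve in $\Lambda_r$, and let
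\[
N_r(f)^2:=\sum_{r\leq|z|\leq r+1}|f(z)|^2 .
\]

\begin{Lemma}\label{cone}
\emph{(i)} Let $e$ be a unit vector of $\Z^d$ and let $f$ solve at $z+e$. Then there is a point $z'$, equal to $z+e$ or to a neighbor of $z+e$ other than $z$, with $|f(z')|\geq|f(z)|/\sigma$. If $z\cdot e=|z|$, then $z'\cdot e=|z'|\in\{|z|+1,|z|+2\}$.

\emph{(ii)} For $f\in\cS_r$ and $0\leq t\leq r$ one has $N_t(f)\leq\e^{C(r-t)}N_r(f)$. In particular, $N_r$ is a norm on $\cS_r$.

\emph{(iii)} For every function $u$ on $\Lambda_{L-1}(x)$ there is a function $f$ on $\Lambda_L(x)$ with $(H-\lambda)f=u$ in $\Lambda_{L-1}(x)$ and $\max|f|\leq\e^{CL}\max|u|$.
\end{Lemma}

\begin{proof}
(i) Solve the equation at $z+e$ for $f(z)$. The remaining coefficients have norms adding up to at most $\sigma$.

(ii) By (i) we have $N_t(f)\leq CN_{t+1}(f)$ for $t<r$, since each $z'$ serves a bounded number of points $z$.

(iii) Put $f=0$ on the first two layers in the direction $e_1$ and on the lateral faces. Then use the equation at $z$ to determine $f(z+e_1)$, layer by layer.
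\end{proof}

We call $\Lambda_\ell(x)$ \emph{$\nu$-good} if every $f$ that solves in $\Lambda_{\ell-1}(x)$ satisfies
\begin{equation}\label{good}
|f(x)|\leq\tfrac12\,\e^{-\nu\ell}\max_{\Lambda_\ell(x)}|f| .
\end{equation}
This property depends only on the edges in $\cE(\Lambda_\ell(x))$.

\begin{Lemma}\label{comparison}
Let $\Omega$ be finite, and let $\omega\geq0$ satisfy $\omega(z')\leq\e^{\nu|z-z'|}\omega(z)$ on $\Omega$. Assume that each $z\in\Omega$ either satisfies $|f(z)|\leq\omega(z)$, or is the center of a cube in $\Omega$ on which $f$ satisfies (\ref{good}). Then $|f|\leq\omega$ on $\Omega$.
\end{Lemma}

\begin{proof}
Let $\eta>0$ and let $M$ be the maximum of $|f|/(\omega+\eta)$. If $M>1$, the second alternative holds at a maximum point and gives $M\leq M/2$. Hence $M\leq1$, and we let $\eta\to0$.
\end{proof}

\subsection{The initial scale}

We call $x$ \emph{$0$-regular} if $H_{\Lambda_R(x)}\geq2\gamma$ holds for $\Phi$ and for every connection that differs from $\Phi$ only on $\cE(\Lambda_1(x))$.

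\begin{Lemma}\label{initial}
The probability that $x$ is not $0$-regular is at most $\exp(-\ell_0^{1/3})$. If $x$ is $0$-regular, then $\Lambda_{\ell_0}(x)$ is $\mu_0$-good.
\end{Lemma}

\begin{proof}
Write $Q_\Lambda(f):=\sum_{\cE(\Lambda)}|f(y)-\Phi_{z,y}f(z)|^2$. A parallel function is locked, so $\Phi^*$ has no nonzero parallel function. Hence $Q_{\Lambda_1}(f)\geq c_1\|f\|_{\Lambda_1}^2$ for all connections near $\Phi^*$, with some $c_1>0$.

Tile $\Z^d$ by translates of $\Lambda_1$, and call a tile frustrated if this inequality holds on it. By (\ref{resample}), each tile is frustrated with probability at least $c$, conditionally on all other edges. Group the tiles into cubes $K$ consisting of $t^d$ tiles, where $t$ is large. Outside an event of probability $\e^{-ct^d}$, the union $Y$ of the frustrated tiles in $K$ satisfies $|Y|\geq c|K|$. This remains true after any change on $\cE(\Lambda_1(x))$, which affects at most $2^d$ tiles.

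In that case $Q_K(f)\geq c_1\|f\|_Y^2$. Kato's inequality gives $Q_K(f)\geq\sum_{\cE(K)}(|f(y)|-|f(z)|)^2$. If $h$ is the mean of $|f|$ on $K$, the Poincar\'e inequality therefore yields
\[
\big\||f|-h\big\|_K^2\leq Ct^2Q_K(f),\qquad h^2|Y|\leq2\|f\|_Y^2+2\big\||f|-h\big\|_K^2 .
\]
Thus $\|f\|_K^2\leq Ct^2Q_K(f)$. Take $t=\lfloor c\gamma^{-1/2}\rfloor$ with $c$ small, and sum over the cubes $K$ meeting $\Lambda_R(x)$. We find that $x$ is $0$-regular outside an event of probability $C\ell_0^{2d}\exp(-c\ell_0^{d/4})$.

Now let $x$ be $0$-regular and $\Lambda=\Lambda_{\ell_0-1}(x)$. The operator $T=1-(H_\Lambda-\lambda)/\sigma$ has range one and satisfies $0\leq T\leq1-\gamma/\sigma$. Also $(H_\Lambda-\lambda)^{-1}=\sigma^{-1}\sum_kT^k$. A solution in $\Lambda$ is this resolvent applied to a function supported at distance $\ell_0-1$ from $x$. Hence
\[
|f(x)|\leq C\ell_0^d\gamma^{-1}(1-\gamma/\sigma)^{\ell_0-1}\max_{\Lambda_{\ell_0}(x)}|f|,
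\]
which implies (\ref{good}) with $\nu=\mu_0$.
\end{proof}

\subsection{Changing the connection on one block}

Let $y$ be $0$-regular and $B=\Lambda_1(y)$. Let $M$ be the operator $H_{\Lambda_R(y)}-\lambda$, and for $g\in G^{\cE(B)}$ let $M_g$ be the same operator for $\Phi^g$. Then $\gamma\leq M_g\leq\sigma$. The difference $W_g:=M_g-M$ is supported in $B$, and $\|W_g\|\leq4d$. For a function $f$ on $\Lambda_R(y)$ we put
\[
D_f(g):=\langle f,W_gf\rangle-\langle W_gf,M_g^{-1}W_gf\rangle .
\]

\begin{Lemma}\label{kick}
The set of $g$ with $|D_f(g)|\geq c\gamma^2\|f\|_B^2$ has Haar measure at least $c\gamma^{\kappa_0}$.
\end{Lemma}

\begin{proof}
Put $u=Mf$ and $J(g)=\langle u,M_g^{-1}u\rangle$. The second order resolvent identity shows that $D_f(g)=\langle u,M^{-1}u\rangle-J(g)$.

Let $g^*$ be the translate of $\Phi^*$ to $B$, and let $f^*=M_{g^*}^{-1}u$. Since $f=f^*+M^{-1}W_{g^*}f^*$, we have $\|f^*\|_B\geq c\gamma\|f\|_B$.

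Let $g$ arise from $g^*$ by replacing one element $g^*_{z',z}$ by $h\in G$. Put $W=M_g-M_{g^*}$ and $\xi=(h-g^*_{z',z})f^*(z')$. The same resolvent identity and $M_g\leq\sigma$ give
\[
J(g)-J(g^*)=-\langle f^*,Wf^*\rangle+\langle Wf^*,M_g^{-1}Wf^*\rangle\geq2\langle f^*(z),\xi\rangle+\sigma^{-1}|\xi|^2 .
\]
If $f^*\neq0$ on $B$, then $f^*$ is not locked. This means that $z,z',h$ can be chosen with $\xi\neq0$ and $\langle f^*(z),\xi\rangle\geq0$. The maximum of the right hand side over $z,z',h$ is therefore positive. It is continuous and homogeneous of degree two in $f^*|_B$, so it is at least $c\|f^*\|_B^2$.

Consequently $|D_f|\geq c\gamma^2\|f\|_B^2$ at $g^*$ or at such a $g$. The function $D_f$ is Lipschitz with constant $C\gamma^{-2}\|f\|_B^2$. Half of this lower bound therefore persists on a ball of radius $c\gamma^4$, whose Haar measure is at least $c\gamma^{\kappa_0}$.
\end{proof}

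\subsection{The multiscale analysis}

For $j\geq1$ we call $x$ \emph{$j$-regular} if the following two conditions hold:
\begin{itemize}
\item The cube $\Lambda_{\ell_j}(x)$ is $\mu_j$-good.
\item The points of $\Lambda_{\ell_j^2/2}(x)$ that are not $(j-1)$-regular can be covered by $\ell_{j-1}$ cubes of radius $2\ell_{j-1}^2$.
\end{itemize}
For every $j\geq0$, $j$-regularity of $x$ depends only on $\cE(\Lambda_{\ell_j^2}(x))$ and implies that $\Lambda_{\ell_j}(x)$ is $\mu_j$-good.

A \emph{directed path} is a sequence $z_0,z_1,\dots$ with $|z_{t+1}-z_t|\leq2$ along which $z_t\cdot e$ strictly increases, for a fixed unit vector $e$ of $\Z^d$.

\begin{Lemma}\label{clean}
Let a directed path with at least $\ell_j^2/10$ steps start at a $j$-regular point. Within $\ell_j^2/10$ steps it reaches a $0$-regular point $y$ such that, for every $t<j$, all points of $\Lambda_{2\ell_{t+1}}(y)$ are $t$-regular.
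\end{Lemma}

\begin{proof}
For $j=0$ take $y=z_0$. For $j\geq1$, enlarge the radii of the $\ell_{j-1}$ covering cubes by $3\ell_j$. Each enlarged cube contains at most $9\ell_j$ points of the path, and $9\ell_j\ell_{j-1}<\ell_j^2/20$. So within $\ell_j^2/20$ steps the path reaches a point $z$ outside all of them. Then $\Lambda_{3\ell_j}(z)$ consists of $(j-1)$-regular points. Apply the induction hypothesis at $z$; it gives a point $y$ with $|y-z|\leq\ell_j$.
\end{proof}

\begin{Proposition}\label{msa}
For all $j\geq0$, $x\in\Z^d$, $\lambda\in[0,\gamma]$ and all $\varepsilon$-nondegenerate $\PP$,
\begin{align}
\PP(x\text{ is not $j$-regular})&\leq\exp(-\ell_j^\zeta),\label{msa1}\\
\PP(\Lambda_L(x)\text{ is not $\mu_{j+1}$-good})&\leq\exp(-L^\zeta)\qquad\text{for }\ell_{j+1}\leq L\leq\ell_{j+2}.\label{msa2}
\end{align}
\end{Proposition}

Lemma \ref{initial} gives (\ref{msa1}) for $j=0$. We assume (\ref{msa1}) for some $j$, and prove (\ref{msa2}) for $j$ and (\ref{msa1}) for $j+1$. We may take $x=0$. Put
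\[
\ell:=\ell_j,\qquad w:=\ell^3,\qquad r_i:=iw,\qquad a_i(f):=N_{r_i}(f).
\]
In what follows, regular means $j$-regular, and only radii $r_i<L$ occur. We will use that $|\Lambda_L|\leq\e^{\ell}$ and $\mu\geq\ell^{-1/2}/(4\sigma)$. Let $X_i$ be the set of irregular points $z$ with $r_{i-1}\leq|z|\leq r_{i+1}$. The proof is divided into four claims.\vspace{1.5mm}

Claim (i): \emph{If $f\in\cS_{r_{i+1}}$ vanishes on $X_i$, then $a_i(f)\leq q\,(a_{i-1}(f)+a_{i+1}(f))$, where $q:=\e^{C\ell-\mu_jw}$.}\vspace{1.5mm}

\emph{Proof}: On $\Omega=\{r_{i-1}-\ell\leq|z|\leq r_{i+1}\}$ take
\[
\omega(z)=\e^{C\ell}\big(a_{i-1}(f)\,\e^{-\mu_j(|z|-r_{i-1})}+a_{i+1}(f)\,\e^{-\mu_j(r_{i+1}-|z|)}\big).
\]
By Lemma \ref{cone} (ii), $|f|\leq\omega$ where $|z|\leq r_{i-1}$ or $|z|\geq r_{i+1}-\ell$. Every other point is a zero of $f$ or the center of a $\mu_j$-good cube in $\Omega$. Lemma \ref{comparison} gives $|f|\leq\omega$ on $\Omega$, and the claim follows after increasing $C$.\vspace{1.5mm}

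Note that $2q\leq\e^{-\mu w/2}$. For $f$ as in claim (i) we obtain
\begin{equation}\label{dich}
a_{i+1}\leq a_i\ \Longrightarrow\ a_i\leq2q\,a_{i-1},\qquad\quad a_{i-1}\leq a_i\ \Longrightarrow\ a_i\leq2q\,a_{i+1}.
\end{equation}
For $i\geq1$ we now define the central quantity of the proof,
\[
k_i:=\max\{\dim Z:\ Z\subset\cS_{r_i}\text{ is a subspace on which }a_i\leq a_{i-1}\}.
\]

Claim (ii): \emph{One has $k_1\leq3^dn$ and $k_{i+1}\leq k_i+n|X_i|$.}\vspace{1.5mm}

\emph{Proof}: Let $Z$ realize $k_{i+1}$, where $i\geq0$. Restriction to $\Lambda_{r_i+1}$ is injective on $Z$, because $a_{i+1}\leq a_i$ there and $a_{i+1}$ is a norm. For $i=0$ this is the first bound. For $i\geq1$, the elements of $Z$ vanishing on $X_i$ form a subspace of codimension at most $n|X_i|$, and on it $a_i\leq a_{i-1}$ by (\ref{dich}).\vspace{1.5mm}

Let $\cG_i$ be the $\sigma$-algebra generated by the edges in $\cE(\Lambda_{r_i+w/4})$, and let $\cA_i$ be the event that
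\[
\text{all $z$ with $r_{i-1}\leq|z|\leq r_{i+\ell}$ are regular, and }k_{i+\ell}\geq k_i .
\]
Then $k_i$ is $\cG_i$-measurable and $\cA_i\in\cG_{i+\ell}$.\vspace{1.5mm}

Claim (iii): \emph{On $\{k_i\geq1\}$ one has $\PP(\cA_i^c\,|\,\cG_i)\geq\ell^{-\kappa}$.}\vspace{1.5mm}

\emph{Proof}: We fix the connection on $\cE(\Lambda_{r_i+w/4})$ and put $\rho:=r_{i+\ell}$. Diagonalizing $a_{i-1}^2$ with respect to $a_i^2$ gives an $a_i$-orthogonal decomposition $\cS_{r_i}=Z^-\oplus Z^+$ with $\dim Z^-=k_i$. Here $a_i\leq a_{i-1}$ on $Z^-$ and $a_{i-1}\leq a_i$ on $Z^+$. Choose $\varphi\in Z^-$ with $a_{i-1}(\varphi)=1$, and a point $y_0$ with
\[
r_{i-1}\leq|y_0|\leq r_{i-1}+1,\qquad|\varphi(y_0)|\geq\e^{-\ell}.
\]
These choices depend only on the fixed edges.

\emph{Step 1: a decaying solution.} Let $\Phi\in\cA_i$, and let $Z\subset\cS_\rho$ realize $k_{i+\ell}$. Applying (\ref{dich}) from the outside inwards, we find on $Z$
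\[
a_i\leq2q\,a_{i-1},\qquad a_{i+\ell}\leq(2q)^{\ell}a_{i-1}.
\]
If the restriction of $f\in Z$ lies in $Z^+$, then $a_{i-1}(f)\leq 2q\,a_{i-1}(f)$. This forces $a_{i+\ell}(f)=0$, so $f=0$. Hence restriction followed by projection maps $Z$ injectively into $Z^-$. This map is onto, because $k_{i+\ell}\geq k_i$. Let $f\in Z$ be the preimage of $\varphi$. Then
\[
a_{i-1}(f-\varphi)\leq a_i(f-\varphi)\leq a_i(f)\leq2q\,a_{i-1}(f).
\]
It follows that $a_{i-1}(f)\leq2$ and $a_{i-1}(f-\varphi)\leq4q$. Therefore
\begin{equation}\label{decay}
|f(y_0)|\geq\e^{-2\ell},\qquad N_\rho(f)\leq2\e^{-\mu w\ell/2}.
\end{equation}

\emph{Step 2: choice of a block.} Choose $e$ with $y_0\cdot e=|y_0|$. Lemma \ref{cone} (i) yields a directed path from $y_0$ along which $|z|$ grows by $1$ or $2$ at each step, while $|f|$ loses at most a factor $\sigma$. Its first point with $|z|\geq r_i+w/2$ is regular. Applying Lemma \ref{clean} there, we get a point $y$ with the properties stated in that lemma and
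\begin{equation}\label{point}
r_i+w/2\leq|y|\leq r_i+w/2+\ell^2,\qquad|y-y_0|\leq2w,\qquad|f(y)|\geq\e^{-Cw}.
\end{equation}
Let $B=\Lambda_1(y)$. No edge of $B$ is among the fixed ones.

\emph{Step 3: most changes on $B$ that preserve $\cA_i$ are excluded.} Let $g\in G^{\cE(B)}$ be such that $\Phi^g\in\cA_i$ as well. We show that
\begin{equation}\label{small}
|D_f(g)|\leq\e^{-\ell_0/2}\|f\|_B^2 .
\end{equation}
Step 1, applied to $\Phi^g$, gives a function $f'$ that solves the equation of $\Phi^g$ in $\Lambda_\rho$. It has the same projection $\varphi$ and satisfies (\ref{decay}). Put
\[
\chi:=f'-f,\qquad\alpha:=\max_{\Lambda_{2\ell_0}(y)}|\chi|,\qquad\tau:=\e^{C\ell}\big(N_\rho(f)+N_\rho(f')\big).
\]
Since $\mu\ell\geq\ell^{1/2}/(4\sigma)$ is large, (\ref{decay}) and (\ref{point}) imply
\begin{equation}\label{tau}
\tau\leq\e^{-w}\|f\|_B .
\end{equation}
The function $\chi$ solves the equation of $\Phi$ in $\Lambda_\rho\setminus B$. Its restriction lies in $Z^+$, so $a_{i-1}(\chi)\leq a_i(\chi)$. On $\Omega=\{r_{i-1}-\ell\leq|z|\leq\rho\}$ consider
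\[
\omega(z)=\alpha\,\e^{-\mu(|z-y|-2\ell_0)}+\e^{C\ell}a_i(\chi)\,\e^{-\mu(|z|-r_{i-1})}+\tau .
\]
We have $|\chi|\leq\omega$ on $\Lambda_{2\ell_0}(y)$ by definition. By Lemma \ref{cone} (ii), the same holds where $|z|\leq r_{i-1}$ or $|z|\geq\rho-\ell$.

For any other $z\in\Omega$, let $t\leq j$ be maximal with $2\ell_t<|z-y|$. Then $z$ is $t$-regular, by Lemma \ref{clean} if $t<j$ and by $\Phi\in\cA_i$ if $t=j$. The cube $\Lambda_{\ell_t}(z)$ lies in $\Omega\setminus B$. Lemma \ref{comparison} therefore gives $|\chi|\leq\omega$ on $\Omega$.

We first use this bound for $r_i\leq|z|\leq r_i+1$. As $\mu w\geq\ell^{5/2}/(4\sigma)$, the term containing $a_i(\chi)$ can be absorbed, and we obtain $a_i(\chi)\leq2\e^\ell(\alpha+\tau)$. We insert this into $\omega$ and use $\mu R=\ell_0^{3/2}/(4\sigma)$. This gives
\begin{equation}\label{rim}
|\chi(z)|\leq\e^{-3\ell_0}\alpha+2\tau\qquad\text{for }|z-y|=R+1 .
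\end{equation}
On $\Lambda_R(y)$ we have $M_g\chi=-W_gf+b$, where $b$ collects the values of $\chi$ at distance $R+1$ from $y$. Hence $\alpha\leq\gamma^{-1}(4d\|f\|_B+\|b\|)$, while $\|b\|\leq C\ell_0^d(\e^{-3\ell_0}\alpha+2\tau)$ by (\ref{rim}). Together with (\ref{tau}), these inequalities give $\|b\|\leq\e^{-\ell_0}\|f\|_B$.

Both $f$ and $f'$ solve their equations in all of $\Lambda_\rho$. Summation by parts thus leaves only terms at the boundary of $\Lambda_\rho$:
\[
|\langle f',W_gf\rangle|\leq4d\,N_\rho(f)N_\rho(f')\leq4d\,\tau^2 .
\]
Finally, $f'=f-M_g^{-1}W_gf+M_g^{-1}b$ on $\Lambda_R(y)$, so that
\[
D_f(g)=\langle f',W_gf\rangle-\langle M_g^{-1}b,W_gf\rangle .
\]
This proves (\ref{small}).

\emph{Step 4: conclusion.} The function $f$ does not depend on $g$, and $\|f\|_B>0$. By (\ref{small}) and Lemma \ref{kick}, we have $\Phi^g\notin\cA_i$ for a set of $g$ of measure at least $c\gamma^{\kappa_0}$. Thus, for all $\Phi$ with the given fixed edges,
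\[
1_{\cA_i}(\Phi)\leq C\gamma^{-\kappa_0}\sum_{y}\int_{G^{\cE(\Lambda_1(y))}}1_{\cA_i^c}(\Phi^g)\,\dd g ,
\]
where the sum runs over the $y\in\Lambda_{2w}(y_0)$ with $|y|\geq r_i+w/2$. By (\ref{resample}),
\[
\PP(\cA_i\,|\,\cG_i)\leq C\gamma^{-\kappa_0}w^d\,\PP(\cA_i^c\,|\,\cG_i),
\]
and claim (iii) follows.\vspace{1.5mm}

Claim (iv): \emph{Outside an event of probability $\e^{-\ell}$, the irregular points of $\Lambda_{\ell_{j+2}}$ can be covered by $\ell$ cubes of radius $2\ell^2$, and $\Lambda_L$ is $\mu_{j+1}$-good.}\vspace{1.5mm}

\emph{Proof}: If there is no such covering, then there are $\ell$ irregular points whose cubes of radius $\ell^2$ are disjoint. The hypothesis (\ref{msa1}) also applies to the conditional law in each of these cubes. This event therefore has probability at most
\[
\big(|\Lambda_{\ell_{j+2}}|\,\e^{-\ell^\zeta}\big)^\ell\leq\e^{-2\ell}.
\]
Outside this event, the set $X$ of irregular points in $\Lambda_L$ satisfies $|X|\leq C\ell^{2d+1}$.

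Consider the indices $i=1,1+\ell,1+2\ell,\dots$ with $r_{i+\ell}<L$. Let $T$ be the number of them with $k_i\geq1$. Let $T'$ be the number of them with $k_i\geq1$ for which $\cA_i$ fails. On $\{k_i\geq1\}$, claim (iii) gives
\[
\EE\big[\exp(-1_{\cA_i^c})\,\big|\,\cG_i\big]\leq\exp(-\ell^{-\kappa}/2).
\]
Since $\cA_i\in\cG_{i+\ell}$, iteration yields $\EE\exp(\ell^{-\kappa}T/2-T')\leq1$.

If $\cA_i$ fails, then either its annulus meets $X$, or $k_{i+\ell}<k_i$. The first case occurs at most $2|X|$ times. By claim (ii), the second occurs at most $3^dn+3n|X|$ times. So $T'\leq\ell^{2d+2}$ when the covering exists. Markov's inequality then shows that $T\leq4\ell^{2d+2+\kappa}$, outside a further event of probability $\exp(-\ell^{2d+2})$.

Now let $f$ solve in $\Lambda_{L-1}$. Call one of our indices $i$ favorable if $k_i=0$ and the annulus of $\cA_i$ does not meet $X$. In that case $k_t=0$ for $i\leq t\leq i+\ell$, by claim (ii). Hence (\ref{dich}) gives
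\[
a_{i+\ell}(f)\geq(2q)^{-\ell}a_i(f)\geq\exp\big((\mu_j-C\ell^{-2})(r_{i+\ell}-r_i)\big)\,a_i(f).
\]
The intervals $[r_i,r_{i+\ell}]$ with favorable $i$ cover $[0,L-1]$ up to a total length of at most $6\ell^{2d+6+\kappa}\leq L\ell^{-2}$. On the remaining part we use Lemma \ref{cone} (ii). Altogether,
\[
|f(0)|\leq\e^{-(\mu_j-C\ell^{-2})L}N_{L-1}(f)\leq\tfrac12\,\e^{-\mu_{j+1}L}\max_{\Lambda_L}|f| ,
\]
which proves claim (iv).\vspace{1.5mm}

Since $L^\zeta\leq\ell$, claim (iv) gives (\ref{msa2}). With $L=\ell_{j+1}$ it also gives (\ref{msa1}) for $j+1$. This proves Proposition \ref{msa}.\hfill$\blacksquare$

\subsection{From one energy to an interval}\label{end}

From now on constants may depend on $\ell_0$. By Proposition \ref{msa}, for all $L\geq\ell_1$, $\lambda\in[0,\gamma]$ and $x$,
\begin{equation}\label{fixed}
\PP(\Lambda_L(x)\text{ is not $\mu$-good at }\lambda)\leq\exp(-L^\zeta).
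\end{equation}
Let $\Pi_\lambda$ be the orthogonal projection in $\ell^2(\Lambda_L(x);\R^n)$ onto the functions that solve in $\Lambda_{L-1}(x)$, and put
\[
I_x:=\{\lambda\in[0,\gamma]:\ \mathrm{tr}\,\Pi_\lambda(x,x)\geq n\,\e^{-2\mu L}\}.
\]
If $\Lambda_L(x)$ is $\mu$-good at $\lambda$, then $\lambda\notin I_x$. If $\lambda\in[0,\gamma]\setminus I_x$, then every solution satisfies $|f(x)|\leq\sqrt n\,\e^{-\mu L}\|f\|_{\Lambda_L(x)}$.

Let $T_\lambda$ be the rectangular matrix of the equations in $\Lambda_{L-1}(x)$. It is surjective by Lemma \ref{cone} (iii), so $\Pi_\lambda=1-T_\lambda^*(T_\lambda T_\lambda^*)^{-1}T_\lambda$. Thus $\mathrm{tr}\,\Pi_\lambda(x,x)$ is a rational function of degree at most $2n|\Lambda_L|$ without poles in $[0,\gamma]$. Consequently $I_x$ is a union of at most $CL^d$ closed intervals.

Let $L=\lfloor|x-y|/3\rfloor\geq\ell_1$. If $I_x$ and $I_y$ intersect, then a left endpoint of a component of one set lies in the other. We condition on all edges outside one of the two cubes and apply (\ref{fixed}) at the endpoints belonging to the other cube. This gives
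\begin{equation}\label{two}
\PP(I_x\cap I_y\neq\emptyset)\leq CL^d\exp(-L^\zeta).
\end{equation}

Suppose that $I_x\cap I_y=\emptyset$. Let $\Lambda$ be a finite cube containing $\Lambda_L(x)\cup\Lambda_L(y)$, and let $(f_k)$ be a real orthonormal eigenbasis of $H_\Lambda$ with eigenvalues $\lambda_k$. By the Cauchy--Schwarz inequality,
\begin{align*}
\sum_{\lambda_k\leq\gamma}|f_k(x)||f_k(y)|&\leq\sqrt n\,\e^{-\mu L}\sum_k\big(\|f_k\|_{\Lambda_L(x)}|f_k(y)|+|f_k(x)|\,\|f_k\|_{\Lambda_L(y)}\big)\\
&\leq CL^{d/2}\e^{-\mu L}.
\end{align*}
Let $\Lambda$ increase to $\Z^d$. By strong convergence, the same quantity bounds $|u(H)(x,y)|$ for all continuous $u$ with $|u|\leq1$ supported in $(-1,\gamma)$. By regularity of the spectral measures, it then bounds the supremum $\mathcal Q(x,y)$ in Theorem \ref{main} (ii). Since $\mathcal Q\leq1$ always, (\ref{two}) proves (ii) with $\zeta'=\zeta/2$.

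By (\ref{two}) and the Borel--Cantelli lemma, almost surely $\mathcal Q(x,y)\leq C_x\e^{-\mu|x-y|/4}$ for all $x,y$, with random constants $C_x$. For $\xi\in\C^n$, the orbit of $1_{[0,\gamma)}(H)\delta_x\xi$ under $\e^{-\mathrm itH}$ is therefore relatively compact. By the RAGE theorem, this vector lies in the closed span of the eigenfunctions of $H$. So the spectrum in $[0,\gamma)$ is pure point. For an eigenvalue $\lambda<\gamma$, the vectors $1_{\{\lambda\}}(H)\delta_x\xi$ span a dense subspace of the eigenspace, and each is $O(\e^{-\mu|y|/4})$. Gram--Schmidt orthogonalization proves (i) with $\mu'=\mu/4$.

For (iii), let $f$ be a real unit vector in the range of $1_{[\lambda-\eta,\lambda+\eta]}(H)$. By Lemma \ref{cone} (iii), $f$ differs on $\Lambda_L(x)$ from an exact solution by at most $\e^{CL}\eta$. Choose $L=\lfloor c\log\eta^{-1}\rfloor$ so that $\e^{CL}\eta\leq\e^{-L}$; we may assume $L\geq\ell_1$. If $\Lambda_L(x)$ is $\mu$-good at $\lambda$, then $|f(x)|\leq2\e^{-\mu L}$. The supremum of $|f(x)|^2$ over such $f$ equals $|1_{[\lambda-\eta,\lambda+\eta]}(H)(x,x)|$. Hence (iii) follows from (\ref{fixed}), and the proof of Theorem \ref{main} is complete.\hfill$\blacksquare$

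\appendix
\section{Appendix}

\begin{proof}[Proof of Proposition \ref{groups}]
In the cases (i)--(iii) there is a set $\mathfrak c$ that meets each orbit $G\xi$ in exactly one point $\bar\xi$ and has the following property:
\begin{equation}\label{chamber}
\text{if $\eta$ is a point of $G\eta$ closest to $\xi$, then $\xi=g\bar\xi$ and $\eta=g\bar\eta$ for some $g\in G$.}
\end{equation}
In case (i), $\mathfrak c$ is a half-line. In case (ii) it consists of the decreasing vectors, and (\ref{chamber}) is the equality case of the rearrangement inequality. In case (iii) it is a closed Weyl chamber. Indeed, a closest point $\eta$ commutes with $\xi$. After conjugation both lie in a fixed Cartan subalgebra, $\xi$ is dominant, and $\eta$ is nonnegative on the simple roots that vanish at $\xi$. If another simple root were negative on $\eta$, its reflection would bring $\eta$ closer to $\xi$.

In each of these cases $G$ contains two elements without a common nonzero fixed vector. For $\mathrm O(1)$ we take $-1$, and for $S_k$ a $k$-cycle. In the other cases the identity component has no nonzero fixed vector, and a compact connected Lie group contains two elements generating a dense subgroup \cite{SU}. Let $\Phi^*$ take these two values on two edges outside a spanning tree of $\Lambda_1$, and let it be the identity elsewhere. Then $\Phi^*$ has no nonzero parallel function.

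Suppose that $f\neq0$ is locked to $\Phi^*$, and let $x\sim y$. By (\ref{chamber}) there is a $g\in G$ with
\[
f(x)=g\overline{f(x)},\qquad\Phi^*_{y,x}f(y)=g\overline{f(y)} .
\]
As the closest point is unique, the stabilizer of $\overline{f(x)}$ fixes $\overline{f(y)}$. By symmetry and connectedness, all $\overline{f(x)}$ have the same stabilizer. Let $\xi\neq0$ be one of these vectors, and put $h(x):=g_x\xi$ for any $g_x$ with $f(x)=g_x\overline{f(x)}$. This is well defined, and the displayed equations give $\Phi^*_{y,x}h(y)=h(x)$. So $h$ is a nonzero parallel function, which is a contradiction.

In case (iv), identify $\R^2$ with $\C$. Choose $\Phi^*$ so that the product of the $\Phi^*_{y,x}$ over the oriented boundary edges $(x,y)$ equals $\e^{2\pi\mathrm i/k}$ for each of the four plaquettes of $\Lambda_1$ in a coordinate plane. A nonzero locked $f$ has no zeros. The angles
\[
\theta(x,y):=\arg\big(\Phi^*_{y,x}f(y)/f(x)\big)
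\]
are antisymmetric and lie in $(-\pi/k,\pi/k)$. Their sum around each of the four plaquettes lies in $(-4\pi/k,4\pi/k)$ and is congruent to $2\pi/k$ modulo $2\pi$. Since $k\geq3$, it equals $2\pi/k$. The sum over the eight outer edges is therefore $8\pi/k$, although each term is less than $\pi/k$. This is a contradiction.
\end{proof}

\end{document}
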